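\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{theorem-main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Positive Ricci curvature in the metastable range]
{Positive Ricci curvature on complete intersections\\ in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
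Let $M^n$ be a regular level set of a smooth map $S^{n+j}\to\R^j$. We show that
$M$ admits a metric of positive Ricci curvature as soon as its connectivity
exceeds $n/3$ by a constant depending only on $j$. In particular this applies to
every closed $r$-connected submanifold $M^n\subset\R^{n+2}$ with $3r>n+20$. It also
follows that, for large $n$, every closed stably parallelizable $n$-manifold of
connectivity at least $n/2-\log_2n+2$ is homeomorphic to a Ricci positive manifold.
The metrics come from a construction on suspensions of arbitrary knots, which works
in families. We use it to show that, in a stable range, every bundle obtained from a
family of concordances of a disc lifts to the observer moduli space of Ricci positive
metrics on $M$.
\end{abstract}

\subjclass[2020]{53C20, 57R40, 57R65, 58D27}
\keywords{Positive Ricci metrics, metastable range, Clifford systems, moduli spaces.}
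\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}
The closed simply connected manifolds of dimension at least five which carry
positive scalar curvature were determined by Gromov and Lawson \cite{GL} and Stolz
\cite{St}. No further obstruction is known for positive Ricci curvature, but there
are far fewer existence theorems. Sha and Yang \cite{SY} treated connected sums of
products of two spheres, and Reiser \cite{Re} treated connected sums of many fibre
bundles. Wraith \cite{Wr} showed that every homotopy sphere which bounds a
parallelizable manifold is Ricci positive; see also \cite{BGN,BG}. Crowley and
Wraith \cite{CW} went on to prove that every $(2k-2)$-connected,
$(2k-1)$-parallelizable $(4k-1)$-manifold, $k\ge2$, is Ricci positive after connected
sum with a homotopy sphere.

The last two results concern manifolds with homology in at most two intermediate
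degrees. They rest on a classification, which exhibits each manifold as the boundary
of an explicit plumbing. When the homology is spread over more degrees the
classification involves the stable homotopy theory of arbitrary finite complexes,
and no list is available. In this paper we prove an existence theorem which needs
no list, and which allows homology in nearly all of the middle third of the degrees.

We call a closed manifold $M^n$ a \emph{complete intersection of codimension $j$} if
it is the zero set of a smooth map $S^{n+j}\to\R^j$ having $0$ as a regular value. It
is then also a complete intersection of codimension $j+1$, so we lose nothing by
taking $j\ge4$. A closed manifold is a complete intersection of some codimension
exactly when it bounds a parallelizable manifold. Let $m_j$ be the least integer
$m\ge4j+3$ for which $\R^{2m}$ carries $j$ anticommuting symmetric involutions. By the
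representation theory of Clifford algebras (see \cite{FKM}),
\[
m_4=20,\qquad m_j<4j+3+2^{j/2}.
\]

\begin{theorem-main}
Let $M^n$ be an $r$-connected complete intersection of codimension $j\ge4$. If
$3r>n+m_j$, then $M$ admits a metric of positive Ricci curvature.
\end{theorem-main}

The conclusion holds for the given smooth structure, and nothing is assumed about
torsion in homology or about the intersection pairing. A closed oriented submanifold
of codimension two in a sphere is always a complete intersection, which gives the
following.

\begin{cor}\label{cor:two}
Every closed $r$-connected submanifold $M^n\subset\R^{n+2}$ with $3r>n+20$ admits a
metric of positive Ricci curvature.
\end{cor}

This covers, for instance, the link of every isolated hypersurface singularity in
$\mathbb C^N$ with $N\ge27$, weighted homogeneous or not. If we ask for more
connectivity, the hypothesis on the codimension can be dropped.

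\begin{cor}\label{cor:log}
For all sufficiently large $n$ the following holds. Let $M^n$ be closed and
$r$-connected, with $r\ge n/2-\log_2n+2$.
\begin{enumerate}
\item[(i)] If $M$ bounds a parallelizable manifold, then $M$ admits a metric of
positive Ricci curvature.
\item[(ii)] If $M$ is stably parallelizable, then $M\#\Sigma$ admits such a metric for
some homotopy sphere $\Sigma$.
\end{enumerate}
\end{cor}

The summand in (ii) cannot be omitted, because of Hitchin's exotic spheres without
positive scalar curvature \cite{Hi}. We do not know whether the dependence on $j$ can
be removed from the Main Theorem. Our method says nothing about manifolds which are
not stably parallelizable, some of which are covered by \cite{CW}.

\subsection{The observer moduli spaces of metrics}
Let $\Diff_{x_0}(M)$ be the group of diffeomorphisms which fix a point $x_0$ and act
trivially on $T_{x_0}M$. The quotient $\M_{x_0}(M)$ of the space of metrics by this
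group is a model for $\BDiff_{x_0}(M)$. Write
$\iota:\M^{\Ric>0}_{x_0}(M)\to\M_{x_0}(M)$ for the inclusion of the Ricci positive
metrics. A class in $\pi_k\M_{x_0}(M)$ is an $M$-bundle over $S^k$, and to lift it
along $\iota$ is to equip this bundle with a fibrewise Ricci positive metric.

Botvinnik, Hanke, Schick and Walsh \cite{BHSW} lifted Hatcher's rational classes for
positive scalar curvature, on every manifold of large odd dimension which carries such
a metric. Botvinnik, Walsh and Wraith \cite{BWW} took up the Ricci positive problem for
the sphere (see also \cite{RW}), leaving other manifolds open. Let $\mathcal C(D^n)$ be
the group of concordances of the disc. Restricting a concordance to its upper end, and
embedding $D^n$ in $M\setminus\{x_0\}$, gives maps
\begin{equation}\label{eq:conc}
B\mathcal C(D^n)\longrightarrow\BDiff_\p(D^n)\longrightarrow\BDiff_{x_0}(M).
\end{equation}

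\begin{theorem}\label{thm:moduli}
Let $M^n$ be as in the Main Theorem. There is a Ricci positive metric $g_0$ on $M$ such
that, for every $k\ge1$ with $n\ge2m_j+3k+7$, the image of
\[
\iota_*:\pi_k(\M^{\Ric>0}_{x_0}(M),[g_0])\longrightarrow\pi_k\M_{x_0}(M)
\]
contains the image of $\pi_kB\mathcal C(D^n)$ under \eqref{eq:conc}.
\end{theorem}

The statement is integral. In this range $\pi_kB\mathcal C(D^n)$ is the group
$\pi_{k+1}\mathrm{Wh}^{\mathrm{Diff}}(*)$ of Waldhausen's theory \cite{WJR}. It contains
Hatcher's classes, whose images under \eqref{eq:conc} have infinite order when $n$ is
odd and $k=4q\ll n$; see \cite[Section 1]{BHSW}. So for each $M$ in the Main Theorem, of
odd dimension large compared with $j$ and $q$, the group
$\pi_{4q}(\M^{\Ric>0}_{x_0}(M),[g_0])$ has elements of infinite order.

\begin{rem}
We make no use of the construction in \cite{BWW}. In Section 3 of the December 2017
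version of that paper, the annular part of each fibre is replaced by the image of the
attaching map. The clutching maps are then orthogonal, so the bundle which receives
metrics there appears to be linear. Theorem \ref{thm:moduli} includes an independent
proof of the main theorem of \cite{BWW}, except that we do not decide whether our $g_0$
on $S^n$ lies in the component of the round metric.
\end{rem}

\subsection{Suspensions of knots}
Both theorems come from one construction. Let $P_1,\dots,P_j$ be anticommuting
traceless symmetric involutions of $\R^{2m}$, and put $Q(y)=(y^TP_1y,\dots,y^TP_jy)$.
We call a smooth map $u:S^d\to\R^j$ with $0$ as a regular value a \emph{knot}. Its zero
set may have any topology. Fix a smooth non-decreasing function $\chi$ on $[0,1]$ which
vanishes to infinite order at $0$, is positive elsewhere, and equals $1$ on $[1/2,1]$.
Set $\hat u(x)=\chi(|x|)\,u(x/|x|)$. The \emph{suspension} of $u$ is the manifold
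\[
M(u)=\{(x,y)\in\R^{d+1}\times\R^{2m}\ :\ |x|^2+|y|^2=1,\ Q(y)=\hat u(x)\},
\]
of dimension $d+2m-j$.

\begin{theorem}\label{thm:knots}
Suppose that $m\ge4j+3$ and $d\ge1$. For every smooth family of knots
$u_b:S^d\to\R^j$, parametrized by a compact manifold, the bundle with fibres $M(u_b)$
admits a fibrewise metric of positive Ricci curvature.
\end{theorem}

For $j=2$ the suspensions are the $O(m)$-manifolds of J\"anich \cite{Ja}, which were
studied as an operation on knots by Bredon \cite{Br} and by Kauffman and Neumann
\cite{KN}. The principle that knots in the metastable range are governed by stable
homotopy theory, and hence are periodic, is due to Farber \cite{Fa}. Our desuspension
argument is a version of it in higher codimension.

To find the metric, we view $M(u)$ as fibred over a domain $\Omega$ in a ball, with
fibres which degenerate over $\p\Omega$. The domain has a conical ridge along the zero
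set of $u$. We shrink the fibres, as in Nash \cite{Na}. For this to succeed $\Omega$ must
be convex and its ridge must be right-angled, which a general knot does not allow in a
flat ball. It does become possible after a conformal change which blows up the boundary
sphere. That change creates negative Ricci curvature, which the shrinking fibres
compensate. The same balance underlies the examples of Pan and Wei \cite{PW}.

Section \ref{sec:gauss} contains the curvature estimate. Section \ref{sec:top} is
topological, and shows that the manifolds of the Main Theorem are suspensions. The
metrics are constructed in Section \ref{sec:metric}.

\section{A curvature estimate for intersections of quadrics}\label{sec:gauss}

\subsection{Clifford systems}
From now on we fix $P_1,\dots,P_j$ as above, with $m\ge4j+3$. For $s\in\R^j$ put
$P_s=\sum s_iP_i$, so that $P_s^2=|s|^2I$. Let
\[
\J=\{s_0I+P_s:\ s_0\in\R,\ s\in\R^j\},\qquad \la S,T\ra=\tfrac1m\tr(ST).
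\]
For $S\in\J$, this space contains every function of $S$ and is preserved by the maps
$T\mapsto STS$ and $L_ST=\frac12(ST+TS)$. Inequalities between elements of $\J$ are
inequalities of symmetric matrices. By a \emph{projection} we mean one of the elements
$\Pi_\theta=\frac12(I+P_\theta)$, $|\theta|=1$. It has rank $m$ and norm $1$.

Every $S\in\J$ can be written as $\alpha_1\Pi_1+\alpha_2\Pi_2$ with $\Pi_1=\Pi_\theta$ and
$\Pi_2=\Pi_{-\theta}$, and then $|S|^2=\alpha_1^2+\alpha_2^2$. The operator $L_S$ has the
eigenvalue $\alpha_i$ on $\Pi_i$. It has the eigenvalue $(\alpha_1+\alpha_2)/2$ on the
orthogonal complement of $\Pi_1,\Pi_2$, which has dimension $j-1$ and consists of the
$P_s$ with $s\perp\theta$. If $S>0$, then
\[
L_S^{-1}T=2\int_0^\infty e^{-tS}\,T\,e^{-tS}\,dt ,
\]
so $L_S^{-1}$ preserves inequalities. Finally put $\mu(y)=\frac12(|y|^2I+P_{Q(y)})$. Then
\begin{equation}\label{eq:mu}
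\la\mu(y),S\ra=y^TSy,\qquad \mu(y)\ge0,\qquad \mu(Sy)=S\mu(y)S .
\end{equation}

\subsection{The estimate}
Let $(U,g)$ be a Riemannian manifold and $A:U\to\J$ a smooth map for which
$\Omega=\{A\ge0\}$ is compact. Let $\p\Omega$ be the set of points of $\Omega$ where $A$ is
singular. We write
\[
A_S=\la A,S\ra,\qquad N=-\nabla^2A,\qquad D_AS=dA(\nabla A_S).
\]
Thus $D_A$ is the symmetric operator on $\J$ with $\la D_AS,T\ra=g(dA_S,dA_T)$.

\begin{prop}\label{prop:gauss}
Assume the following.
\begin{enumerate}
\item[(a)] On $\Omega$ we have $N(\xi,\xi)>0$ for all $\xi\ne0$.
\item[(b)] On $\Omega\setminus\p\Omega$ the form $\Ric_g+\frac74\la A^{-1},N\ra$ is positive
definite.
\item[(c)] At each point of $\p\Omega$, and for each projection $\Pi$ with $A\Pi=0$, the
number $c=|dA_\Pi|^2$ is positive and
\[
|D_AS-cS|\le\tfrac1{200}\,c\,|S|\qquad\text{for all $S\in\J$ with $AS=0$.}
\]
\end{enumerate}
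Then for all sufficiently small $\epsilon>0$ the set
\[
M_\epsilon(A)=\{(x,y)\in U\times\R^{2m}:\ \mu(y)=\epsilon^2A(x)\}
\]
is a closed submanifold, and the metric induced on it by $g+|dy|^2$ has positive Ricci
curvature. The bound on $\epsilon$ is uniform in compact families.
\end{prop}

\begin{proof}
By \eqref{eq:mu}, $M_\epsilon(A)$ is a compact subset of $\Omega\times\R^{2m}$. It is cut out by
the functions $F_S=y^TSy-\epsilon^2A_S$, $S\in\J$.

\emph{Step 1: the normal space.} We have $\nabla F_S=(-\epsilon^2\nabla A_S,\,2Sy)$. On
$M_\epsilon(A)$ we also have $y^TSTy=\epsilon^2\la L_AS,T\ra$. So the Gram operator of these
gradients is
\[
G=4\epsilon^2L_A+\epsilon^4D_A .
\]
At the point under consideration write $A=\alpha_1\Pi_1+\alpha_2\Pi_2$ with
$\alpha_1\ge\alpha_2\ge0$, and set
\[
c=|dA_{\Pi_2}|^2,\qquad \tilde\alpha_i=\alpha_i+\tfrac14c\epsilon^2,\qquad
\tilde A=\tilde\alpha_1\Pi_1+\tilde\alpha_2\Pi_2,\qquad L=L_{\tilde A}.
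\]
By (c) we have $\tilde A>0$, and
\[
G=4\epsilon^2(1+\mathcal E)L,\qquad\text{where}\quad
\mathcal E=\tfrac14\epsilon^2(D_A-c)L^{-1}.
\]

We claim that $\|\mathcal E\|\le1/100$ on all of $\Omega$ once $\epsilon$ is small. Consider a
sequence with $\epsilon\to0$ along which the points converge to some $x$ and the projections
$\Pi_2$ converge. If $A(x)>0$, then $L^{-1}$ is bounded and $\mathcal E\to0$. If $A(x)$ is
singular but non-zero, then $L^{-1}$ is bounded on $\Pi_2^\perp$, while
$|\mathcal E\Pi_2|\le|D_A\Pi_2-c\Pi_2|/c$. If $A(x)=0$, we use
$\|\mathcal E\|\le\|D_A-c\|/c$. In each case (c) gives $\limsup\|\mathcal E\|\le1/200$, which
proves the claim.

In particular $G$ is invertible, so $M_\epsilon(A)$ is a submanifold of codimension $j+1$.
The symmetric operator $L^{-1/2}GL^{-1/2}$ is conjugate to $4\epsilon^2(1+\mathcal E)$.
Therefore
\begin{equation}\label{eq:Ginv}
4\epsilon^2G^{-1}=L^{-1}(1+\mathcal E)^{-1},\qquad
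4\epsilon^2\la G^{-1}S,S\ra\le\tfrac{100}{99}\la L^{-1}S,S\ra .
\end{equation}

\emph{Step 2: the Gauss equation.} Let $h$ be the $\J$-valued symmetric form with
$h_S:=\la h,S\ra=\nabla^2F_S$. On a vector $X=(\xi,\eta)$ its value is
\[
h(X,X)=2\mu(\eta)+\epsilon^2N(\xi,\xi).
\]
By (a), for small $\epsilon$ and every projection $\Pi$, the form $h_\Pi$ has all its
eigenvalues in $[0,2]$. Its trace over $TU\times\R^{2m}$ lies in $[2m,2m+1]$.

Let $X$ be tangent to $M_\epsilon(A)$, let $(e_a)$ be an orthonormal tangent frame, and put
$H=\sum_ah(e_a,e_a)$. The Gauss equation reads
\begin{equation}\label{eq:gauss}
\Ric(X,X)=\mathcal R(X)+\la G^{-1}H,h(X,X)\ra-\sum_a\la G^{-1}h(X,e_a),h(X,e_a)\ra .
\end{equation}
Here $\mathcal R(X)=\sum_aR(X,e_a,e_a,X)$, and $R$ is the curvature of $g+|dy|^2$. Put
\[
\Theta=\la\tilde A^{-1},h(X,X)\ra
=\frac{h_{\Pi_1}(X,X)}{\tilde\alpha_1}+\frac{h_{\Pi_2}(X,X)}{\tilde\alpha_2}\ \ge0 .
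\]

The normal space has dimension $j+1$, so the eigenvalues of $H$ lie in
$[2m-2j-2,\,2m+1]$. Hence
\[
|(1+\mathcal E)^{-1}H-H|\le\frac{\sqrt2\,(2m+1)}{99}\le\frac m{25},
\]
and so $(1+\mathcal E)^{-1}H\ge(1.96\,m-2j-2)I$. Now $L^{-1}$ preserves inequalities,
$L^{-1}I=\tilde A^{-1}$, and $h(X,X)\ge0$. From \eqref{eq:Ginv} we obtain
\begin{equation}\label{eq:plus}
4\epsilon^2\la G^{-1}H,h(X,X)\ra\ge(1.96\,m-2j-2)\,\Theta .
\end{equation}

For the last term of \eqref{eq:gauss}, the bound on the eigenvalues of $h_\Pi$ gives
$\sum_ah_\Pi(X,e_a)^2\le2h_\Pi(X,X)$. A unit element of $\J$ orthogonal to $\Pi_1$ and
$\Pi_2$ has the form $S=(\Pi_\vartheta-\Pi_{-\vartheta})/\sqrt2$. Since
$\Pi_\vartheta+\Pi_{-\vartheta}=\Pi_1+\Pi_2$, it satisfies
\[
\sum_ah_S(X,e_a)^2\le2\bigl(h_{\Pi_1}(X,X)+h_{\Pi_2}(X,X)\bigr).
\]
The eigenvalue of $L^{-1}$ on such an $S$ is at most $2/\tilde\alpha_i$ for both $i=1$ and
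$i=2$. Summing over an eigenbasis of $L$ we find
\begin{equation}\label{eq:minus}
\sum_a\la L^{-1}h(X,e_a),h(X,e_a)\ra\le\bigl(2+4(j-1)\bigr)\Theta .
\end{equation}
For $m\ge4j+3$ we have $1.96\,m-2j-2-\frac{100}{99}(4j-2)\ge7$. Combining
\eqref{eq:Ginv}--\eqref{eq:minus} yields
\begin{equation}\label{eq:ric}
\Ric(X,X)\ge\mathcal R(X)+\tfrac74\la\tilde A^{-1},N(\xi,\xi)\ra
+\tfrac7{2\epsilon^2}\,\eta^T\tilde A^{-1}\eta .
\end{equation}

\emph{Step 3: the ambient term.} The last term of \eqref{eq:ric} is positive unless
$\eta=0$. It remains to show that the sum of the other two is positive when $\xi\ne0$. There
are constants $c_1,c_2>0$, independent of $\epsilon$, with
\[
|\mathcal R(X)|\le c_1|\xi|^2,\qquad
\la\tilde A^{-1},N(\xi,\xi)\ra\ge c_2|\xi|^2/\tilde\alpha_2 .
\]
This settles the region $\{\alpha_2\le\alpha_*\}$, for a small fixed $\alpha_*>0$ and all small
$\epsilon$. On the compact set $\{\alpha_2\ge\alpha_*\}$ the $TU$-component of every unit normal
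vector is $O(\epsilon)$, by the formula for $\nabla F_S$. There
$\mathcal R(X)=\Ric_g(\xi,\xi)+O(\epsilon^2)|\xi|^2$ and $\tilde A=A+O(\epsilon^2)$, so (b) finishes
the proof. Each of these compactness arguments applies equally with parameters.
\end{proof}

\section{Suspensions of knots}\label{sec:top}

\subsection{Preliminary constructions}
It is convenient to let the radius of the ambient sphere vary.

\begin{lemma}\label{lem:smooth}
Let $u:S^d\to\R^j$ be a knot and let $1/2<t\le1$. Then the equations
\begin{equation}\label{eq:model}
|x|^2+|y|^2=t^2,\qquad Q(y)=\hat u(x)
\end{equation}
have independent differentials at every solution. The manifold $M(u)$ is simply connected.
\end{lemma}

\begin{proof}
Suppose that $s_0(|x|^2+|y|^2)+s\cdot(Q(y)-\hat u(x))$ is critical at a solution.
Differentiating in $y$, and then radially in $x$, gives
\[
(s_0I+P_s)y=0,\qquad 2s_0|x|=\chi'(|x|)\,s\cdot u(x/|x|).
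\]
If $y=0$, then $|x|=t$ and $u(x/|x|)=0$. So $s_0=0$, and then $s=0$ because $0$ is a regular
value of $u$. If $y\ne0$, then $|s_0|=|s|$. Should this be non-zero, we may take $s_0=1$. The
first equation gives $s\cdot\hat u(x)=-|y|^2<0$. Thus $x\ne0$ and $s\cdot u<0$, contradicting the
second equation.

Now take $t=1$. The differentials of $|y|^2$ and the $Q_i$ are independent wherever
$|Q(y)|<|y|^2$. So the corresponding part of $M(u)$ is a fibre bundle over the star-shaped
set $\{|\hat u(x)|<1-|x|^2\}$, with fibre $F=Q^{-1}(0)\cap S^{2m-1}$. Split $y=y_++y_-$ into
eigenvectors of $P_j$. Then $F$ is given by $|y_+|=|y_-|$ and $y_+\perp P_iy_-$ for $i<j$. It is
an $S^{m-j}$-bundle over $S^{m-1}$, and so it is simply connected. The rest of $M(u)$ consists
of a copy of $u^{-1}(0)$ and an $S^{m-1}$-bundle over $S^d\setminus u^{-1}(0)$. These have
codimension $2m$ and $m-j+1$, both at least $3$. General position completes the proof.
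\end{proof}

By Ehresmann's theorem, a family of knots therefore determines a smooth bundle. Up to
isomorphism this bundle is unaffected by a change of $t$ in \eqref{eq:model}, or by a homotopy
through families of knots.

We will build suspensions one equation at a time. Suppose that $0\le i<j$ and that both
$u_{\le i}=(u_1,\dots,u_i)$ and $u_{\le i+1}$ are knots. Let $Y_i\subset S^d$ be the zero set of
$u_{\le i}$. Let $M_i$ be its suspension with respect to $P_1,\dots,P_i$. In particular
$Y_0=S^d$ and $M_0=S^{d+2m}$. Put
\[
Y_i^+=Y_i\cap\{u_{i+1}\ge0\},\qquad M_i^+=M_i\cap\{Q_{i+1}(y)\le\hat u_{i+1}(x)\}.
\]
These are compact manifolds with boundaries $Y_{i+1}$ and $M_{i+1}$. Let $E_\pm$ be the
eigenspaces of $P_{i+1}$, and let $S(E_\pm)\cong S^{m-1}$ be their unit spheres. The forms
$Q_1,\dots,Q_i$ vanish on $E_-$. So the join $Y_i*S(E_-)$, formed in
$S^{d+2m}=S^d*S^{2m-1}$, lies in $M_i$, and $Y_i^+*S(E_-)$ lies in $M_i^+$.

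\begin{lemma}\label{lem:join}
\begin{enumerate}
\item[(i)] The inclusion $Y_i^+*S(E_-)\to M_i^+$ is a homotopy equivalence.
\item[(ii)] If $Y_i$ is non-empty, the inclusion $Y_i*S(E_-)\to M_i$ is $(\dim M_i-m)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\chi(t)/(1-t^2)$ is a homeomorphism of $[0,1)$ onto $[0,\infty)$. After
reparametrizing the join coordinate of $S^d*S^{2m-1}$, we may therefore replace $\chi(t)$ by
$t^2$. All the conditions are then homogeneous. With $y=y_++y_-$, they read
\[
2\,y_+\cdot P_ay_-=\hat u_a(x)\quad(a\le i),\qquad |y_+|^2\le\hat u_{i+1}(x)+|y_-|^2 .
\]
The vectors $P_ay_-\in E_+$ are mutually orthogonal and have length $|y_-|$. So for fixed
$(x,y_-)$ the solutions $y_+$ form a compact convex set. It is non-empty exactly when
\[
|y_-|^2\ge|x|^2\,\psi(x/|x|),\qquad\text{where}\quad
\psi=\tfrac12\bigl(|u_{\le i+1}|-u_{i+1}\bigr).
\]
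Let $Z$ be the subset of the unit sphere of $\R^{d+1}\times E_-$ on which this inequality holds.
Forgetting $y_+$ and normalizing defines a map from $M_i^+$ onto $Z$. Its fibres are
homeomorphic to compact convex sets, and it is the identity on the join. By the Vietoris
theorem for homotopy \cite{Sm1}, it is a weak equivalence.

The function $\psi\ge0$ is continuous and vanishes exactly on $Y_i^+$. Rescaling $|x|$ along rays
identifies $Z$ with the quotient of $D^{d+1}\times S(E_-)$ in which $\{\omega\}\times S(E_-)$ is
collapsed to a point for each $\omega\in Y_i^+$. The join corresponds to the part lying over
the cone on $Y_i^+$. This cone is a strong deformation retract of $D^{d+1}$, so the join is a
deformation retract of $Z$.

(ii) Take $u_{i+1}\equiv1$. By (i), $M_i^+\simeq Y_i*S(E_-)$. Applying (i) to $-u_{i+1}$ and
$-P_{i+1}$ shows that the closure of $M_i\setminus M_i^+$ is homotopy equivalent to $S(E_+)$. By
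excision and duality, $H_q(M_i,M_i^+)\cong H^{\dim M_i-q}(S^{m-1})$, which vanishes for
$q\le\dim M_i-m$. Both spaces are simply connected, so the Hurewicz theorem applies.
\end{proof}

\subsection{Wall's embedding theorem}
Let $f:K\to V$ be a map from a finite simply connected complex to a closed simply connected
manifold. A \emph{thickening of $f$} is a compact codimension zero submanifold $T\subset V$ with
simply connected boundary, together with a homotopy equivalence $K\to T$ which is homotopic
in $V$ to $f$.

\begin{theorem}[Wall \cite{Wa}]\label{thm:wall}
Suppose that $\dim K\le l\le\dim V-3$ and $\dim V\ge6$. If $f$ is $(2l-\dim V+1)$-connected, then
it has a thickening. If $f$ is $(2l-\dim V+2)$-connected, then any two thickenings of $f$ are
concordant, and in particular diffeomorphic.
\end{theorem}

\subsection{Desuspension}
We can now recognize suspensions.

\begin{prop}\label{prop:desusp}
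Let $W^{n+1}$ be a compact manifold such that $W$ and $M=\p W$ are $r$-connected and
$W\times D^{j-1}$ embeds in $S^{n+j}$. Suppose that $2r<n$ and $3r>n+m$. Then $M$ is diffeomorphic
to $M(u)$ for some knot $u:S^{n+j-2m}\to\R^j$ with non-empty zero set.
\end{prop}

\begin{proof}
The two inequalities imply that $r\ge m+2$ and $n\ge2m+5$. By duality the cohomology of $W$
vanishes above degree $n-r$, with any coefficients. So $W$ is homotopy equivalent to a finite
complex $K$ whose cells, apart from the base point, have dimensions between $r+1$ and $n-r$. We
have
\begin{equation}\label{eq:stable}
n-r-m\le2(r-m)+1 .
\end{equation}
By Freudenthal's theorem, the attaching maps of $K$ can therefore be desuspended $m$ times.
Thus $K\simeq K'*S^{m-1}$, where $K'$ is finite, $(r-m)$-connected, and of dimension at most
$n-r-m$.

Put $W_i=W\times D^{j-1-i}$ for $0\le i\le j-1$, with corners rounded. Then $W_0\subset S^{n+j}$ and
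$W_{i+1}\subset\p W_i$ are codimension zero submanifolds, and each $\p W_i$ is $r$-connected. Let
$d=n+j-2m$. We construct functions $u_1,\dots,u_j$ on $S^d$ in turn, so that
\begin{itemize}
\item $M_i\cong\p W_{i-1}$ for $1\le i\le j$;
\item $Y_i$ is $(r-m)$-connected for $i\le j-1$.
\end{itemize}
The case $i=j$ of the first property is the assertion to be proved.

Suppose that $u_1,\dots,u_i$ have been found, where $0\le i\le j-1$. Note that
\[
\dim M_i=n+j-i\ge n+1,\qquad \dim Y_i=n+j-i-2m\ge n+1-2m .
\]
We may regard $W_i$ as a submanifold of the $r$-connected manifold $M_i$. It is then a thickening
of a map $f:K\to M_i$. Since $n-r\le\dim M_i-m$, Lemma \ref{lem:join}(ii) lets us deform $f$ into
$Y_i*S(E_-)$. By \eqref{eq:stable} and Freudenthal's theorem, the resulting map is homotopic to
$f'*\mathrm{id}$ for some $f':K'\to Y_i$.

The map $f'$ is $(r-m)$-connected, because its source and target are. Moreover
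\[
\dim Y_i-(n-r-m)\ge r-m+1\ge3,\qquad 2(n-r-m)-\dim Y_i+1\le n-2r<r-m .
\]
So Theorem \ref{thm:wall} provides a thickening $Y_i^+\subset Y_i$ of $f'$. Choose $u_{i+1}$ so that $0$
is a regular value of its restriction to $Y_i$ and $Y_i^+=Y_i\cap\{u_{i+1}\ge0\}$. Then $u_{\le i+1}$ is a
knot, and its zero set $Y_{i+1}=\p Y_i^+$ is non-empty and simply connected. If $i\le j-2$, duality
gives $H_q(Y_i^+,Y_{i+1})=0$ for $q\le r-m+1$. Hence $Y_{i+1}$ is $(r-m)$-connected in that case.

By Lemma \ref{lem:join}(i), the composite $K'*S^{m-1}\to Y_i^+*S(E_-)\to M_i^+$ is a homotopy
equivalence. The boundary $M_{i+1}$ of $M_i^+$ is simply connected by Lemma \ref{lem:smooth}. So
$M_i^+$ is a second thickening of $f$. The map $f$ is $r$-connected, and
\[
2(n-r)-\dim M_i+2\le n-2r+1\le r .
\]
Theorem \ref{thm:wall} now gives $M_i^+\cong W_i$, and therefore $M_{i+1}\cong\p W_i$.
\end{proof}

To apply this we need a suitable manifold $W$. It is obtained by the usual ambient surgery;
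compare \cite{Le}.

\begin{lemma}\label{lem:seifert}
Let $M^n\subset S^{n+j}$ be an $r$-connected complete intersection, where $j\ge4$ and $2\le2r<n$.
Then $M$ bounds a compact $r$-connected submanifold $W\subset S^{n+j}$ with trivial normal bundle.
\end{lemma}

\begin{proof}
The preimage of a generic ray under the defining map is a compact manifold $W$ with trivial
normal bundle and boundary $M$. After discarding closed components, $W$ is connected. Suppose
that it is $(p-1)$-connected, where $1\le p\le r$. Its complement is simply connected, since
the codimension is at least $3$. For $q\le p$, duality gives
\[
\tilde H_q(S^{n+j}\setminus W)\cong H_{q-j+2}(W,M)=0 .
\]
So the complement is $p$-connected.

Represent a generator of $\pi_pW$ by an embedded sphere in the interior of $W$. Its push-off
along the first normal field bounds a disc in the complement. As $2(p+1)<n+j$, we obtain an
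embedded disc $\Delta$ which meets $W$ only in the given sphere. The other $j-2$ normal fields of
$W$ extend to independent normal fields of $\Delta$, because the Stiefel manifold
$V_{n+j-p-1,\,j-2}$ is $(n-p)$-connected. Thickening $\Delta$ in the complementary normal
directions gives a handle, along which we perform a surgery on $W$ inside $S^{n+j}$. The normal
bundle remains trivial. Since $2p<n$, the surgery kills the chosen generator and leaves $W$
$(p-1)$-connected. Finitely many such steps make $W$ $r$-connected.
\end{proof}

\section{The fibrewise Ricci positive metric construction}\label{sec:metric}

\subsection{Foreword}
We now prove Theorem \ref{thm:knots}, by writing $M(u)$ as $M_\epsilon(A)$ for data $(g,A)$ which
satisfy Proposition \ref{prop:gauss}. The metric $g$ depends only on $d$. We first use $u$ to define
a matrix function $B$, depending on a small parameter $\lambda$, for which $\{B\ge0\}$ is convex with a
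right-angled ridge. We then modify $B$, using a large parameter $\Lambda$, to obtain a concave function
$A$. The parameters are chosen in the order $\lambda,\Lambda,\epsilon$. We suppress the family parameter
$b$, since every estimate is uniform on compact families and every formula is smooth in $b$.

We begin with a normalization. The $j\times j$ matrix $\Gamma=du\,du^T+|u|^2I$ is positive definite on
all of $S^d$. The maps $\Gamma^{-t/2}u$, $0\le t\le1$, are knots with the same zero set as $u$. Replacing $u$
by $\Gamma^{-1/2}u$, we may assume that $du_1,\dots,du_j$ are orthonormal along $u^{-1}(0)$. We extend $u$
to $\R^{d+1}\setminus\{0\}$ so that it is constant on rays.

\subsection{The metric on the ball}
Let $g_E$ be the Euclidean metric on the open unit ball of $\R^{d+1}$. Put
\[
\rho=\tfrac12(1-|x|^2),\qquad \sigma=\rho^{1/2},\qquad \delta=\frac1{10(d+1)},\qquad g=\rho^{-2\delta}g_E .
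\]
The Hessians of a function $f$ in the two metrics are related by
\begin{equation}\label{eq:hess}
\nabla^2_gf=\nabla^2_Ef+\frac\delta\rho\,(d\rho\otimes df+df\otimes d\rho)-\frac\delta\rho\,g_E(d\rho,df)\,g_E .
\end{equation}
We have $\nabla_E^2\rho=-g_E$ and $g_E(d\rho,d\rho)=|x|^2$. So \eqref{eq:hess} and the conformal change formula
for the Ricci tensor give
\begin{align*}
T:=-\frac{\nabla_g^2\sigma}{\sigma}&=\frac1{2\rho}\,g_E+\frac{\delta|x|^2}{2\rho^2}\,g_E
+\frac{\frac14-\delta}{\rho^2}\,d\rho^2,\\
-\Ric_g&=\frac{2d\,\delta}{\rho}\,g_E+\frac{(\delta+(d-1)\delta^2)|x|^2}{\rho^2}\,g_E
+\frac{(d-1)(\delta-\delta^2)}{\rho^2}\,d\rho^2 .
\end{align*}
Comparing these term by term shows that
\begin{equation}\label{eq:T}
T>0,\qquad \Ric_g\ge-\tfrac{11}5\,T .
\end{equation}

\subsection{Specifying the domain}
Choose a smooth function $\phi$ on $[0,\infty)$ with $\phi(s)=s$ on $[0,1]$, which is constant for large $s$
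and satisfies
\[
0\le\phi'\le1,\qquad -\frac{\delta}{4(1+s)}\le\phi''(s)\le0 .
\]
This is possible because $\int^\infty ds/(1+s)$ diverges. For small $\lambda>0$ put
\[
u_\lambda=\lambda\,\phi(|u|/\lambda)\,\frac u{|u|},\qquad
B=(\rho-\lambda)I+P_{\hat u_\lambda},\qquad \Omega=\{B\ge0\}.
\]
The map $u_\lambda$ is the product of $u$ with a smooth positive function. The equation $\mu(y)=B(x)$ is the
system \eqref{eq:model} for the knot $2u_\lambda$, with $t^2=1-2\lambda$. Hence
\begin{equation}\label{eq:MB}
M_1(B)\cong M(u),
\end{equation}
and in families this is an isomorphism of bundles.

The set $\Omega$ is compact, and $\rho=O(\lambda)$ on $\p\Omega$. So for small $\lambda$ we have $|x|^2>3/4$ and $\chi=1$
near $\p\Omega$. There the eigenvalues of $B$ are
\[
\ell_\pm=\rho-\lambda\pm\lambda\,\phi(|u|/\lambda).
\]
We call a point of $\p\Omega$ a \emph{face point} if $u\ne0$, and a \emph{ridge point} if $u=0$. The ridge points
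are those at which $B=0$.

\begin{lemma}\label{lem:convex}
For all sufficiently small $\lambda$ the following hold.
\begin{enumerate}
\item[(i)] Let $f=\ell_-$ near a face point, or let $f=e^TBe$ near a ridge point, where $e\in\R^{2m}$ is any
unit vector. At that point $df\ne0$, and $\nabla_g^2f$ is negative definite on $\ker df$.
\item[(ii)] At points of $\p\Omega$ with $|u|\le\lambda$ we have $\|D_B-c\|\le c/400$, where $c=|dB_\Pi|^2$ and $\Pi$ is any
projection.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In both cases $f-\rho$ is constant on rays, so $g_E(d\rho,df)=|x|^2>3/4$. On $\p\Omega$ we have
$\rho=\lambda(1+\phi)$, where $\phi=\phi(|u|/\lambda)$. By \eqref{eq:hess},
\[
\nabla_g^2f\le\nabla_E^2f-\frac{3\delta}{4\lambda(1+\phi)}\,g_E\qquad\text{on }\ker df .
\]
Near a ridge point $f=\rho-\lambda+Q(e)\cdot u$, so $\nabla_E^2f$ is bounded independently of $\lambda$. At a face point
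\[
\nabla_E^2f=-g_E-\lambda^{-1}\phi''\,(d|u|)^2-\phi'\,\nabla_E^2|u| .
\]
The norm on $\R^j$ is convex, so $\nabla_E^2|u|$ is bounded below. Where $\phi''\ne0$ we have $|u|=O(\lambda)$, and then
$(d|u|)^2\le2g_E$ by our normalization. Since $\phi(s)\le s$, we get in both cases
\[
\nabla_E^2f\le\Bigl(c_0+\frac{\delta}{2\lambda(1+\phi)}\Bigr)g_E ,
\]
with $c_0$ independent of $\lambda$. As $\phi$ is bounded, (i) follows for small $\lambda$.

(ii) The inequality is conformally invariant, so we may work with $g_E$. At these points
$dB=d\rho\,I+P_{du}$. As $\lambda\to0$, the covectors $d\rho,du_1,\dots,du_j$ tend uniformly to an orthonormal
system. Hence $D_B$ tends to twice the identity, and $c$ tends to $2$.
\end{proof}

\subsection{Concavity}
Fix $\lambda$ as in Lemma \ref{lem:convex}. For $\Lambda>0$ we define, on the neighbourhood $U=\{\sigma I+\Lambda B>0\}$ of
$\Omega$,
\[
C=\sigma(\sigma I+\Lambda B)^{-1},\qquad A=\Lambda BC .
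\]
This is the parallel sum of $\Lambda B$ and $\sigma I$ in the sense of Anderson and Duffin \cite{AD}. We have
$\{A\ge0\}=\Omega$. On $\Omega$ we have $A\le\sigma I$ and $0<C\le I$, and $A$ has the same kernel as $B$. By \eqref{eq:mu}, the
map $(x,y)\mapsto(x,\epsilon(\Lambda C)^{1/2}y)$ is a diffeomorphism
\begin{equation}\label{eq:MA}
M_1(B)\cong M_\epsilon(A).
\end{equation}

For $v\in\R^{2m}$, the number $v^TAv$ is the minimum of $\Lambda v_1^TBv_1+\sigma|v_2|^2$ over all decompositions
$v=v_1+v_2$. The minimum is attained at $v_1=Cv$, where $v_2=\Lambda Bv_1/\sigma$. Let a prime denote the derivative
along a $g$-geodesic with initial velocity $\xi$. Differentiating the minimum gives
\begin{align}
A'&=\Lambda\,CB'C+\sigma'(I-C)^2,\label{eq:A1}\\
v^TA''v&=\Lambda\,v_1^TB''v_1+\sigma''|v_2|^2-2\Lambda\,w^T(B+\sigma\Lambda^{-1}I)^{-1}w,\label{eq:A2}
\end{align}
where $w=B'v_1-(\sigma'/\sigma)Bv_1$.

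\begin{lemma}\label{lem:concave}
For all sufficiently large $\Lambda$ we have $N(\xi,\xi)\ge\frac9{10}\,\sigma\,T(\xi,\xi)\,I$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector. For $z\in\R^{2m}$ put $w(z)=B'z-(\sigma'/\sigma)Bz$ and
\[
\Psi_\Lambda(z)=\frac{\Lambda\,T(\xi,\xi)}{20\,\sigma}\,|Bz|^2-z^TB''z+2\,w(z)^T(B+\sigma\Lambda^{-1}I)^{-1}w(z).
\]
Since $\sigma''=-\sigma T(\xi,\xi)$, equation \eqref{eq:A2} says that
\begin{equation}\label{eq:NPsi}
v^TN(\xi,\xi)v=\tfrac{19}{20}\,\sigma\,T(\xi,\xi)\,|v_2|^2+\Lambda\,\Psi_\Lambda(v_1).
\end{equation}
We claim that there is a constant $c_3>0$ with $\Psi_\Lambda(z)\ge c_3|z|^2$ on $\Omega$ for all large $\Lambda$.

If not, there is a sequence with $\Lambda\to\infty$, $|z|=1$ and $\limsup\Psi_\Lambda(z)\le0$. We may assume that the
points, the vectors $\xi$ and the vectors $z$ converge. The first term of $\Psi_\Lambda$ is bounded above, so
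$Bz\to0$. Hence the limit point lies in $\p\Omega$, and $z$ tends to a unit vector $e\in\ker B$. For any fixed
$t>0$ we eventually have $\sigma/\Lambda<t$. So at the limit point
\begin{equation}\label{eq:limit}
2(B'e)^T(B+tI)^{-1}B'e\le e^TB''e\qquad\text{for all }t>0 .
\end{equation}
Letting $t\to0$, we see that $B'e$ is orthogonal to $\ker B$.

At a ridge point this means that $B'e=0$. Then $f=e^TBe$ has $f'=0$, and $f''\ge0$ by \eqref{eq:limit}. At a
face point we get $\ell_-'=e^TB'e=0$. The formula for the second derivative of an eigenvalue and
\eqref{eq:limit} then give
\[
\ell_-''=e^TB''e-2|B'e|^2/\ell_+\ge0 .
\]
Both conclusions contradict Lemma \ref{lem:convex}(i), so the claim holds.

The lemma now follows from \eqref{eq:NPsi} and the inequality $|v|^2\le\frac{19}{18}|v_2|^2+19|v_1|^2$, because
$\sigma T$ is bounded on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knots}]
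We check the hypotheses of Proposition \ref{prop:gauss} for large $\Lambda$. Condition (a) follows from
Lemma \ref{lem:concave}. Since $A\le\sigma I$, the same lemma gives $\la A^{-1},N\ra\ge\frac95T$. By \eqref{eq:T},
\[
\Ric_g+\tfrac74\la A^{-1},N\ra\ge\bigl(\tfrac{63}{20}-\tfrac{11}5\bigr)T>0,
\]
which is (b).

For (c), consider a point of $\p\Omega$, a projection $\Pi$ with $B\Pi=0$, and an element $S\in\J$ with $BS=0$.
Then $CS=SC=S$, so \eqref{eq:A1} gives $dA_S=\Lambda\,dB_S$. Put $c=|dB_\Pi|^2$. It is bounded away from zero on
$\p\Omega$ by Lemma \ref{lem:convex}(i), and $|dA_\Pi|^2=\Lambda^2c$. Using \eqref{eq:A1} again we find
\[
\Lambda^{-2}D_AS-cS=C\,(D_BS-cS)\,C+O(\Lambda^{-1})|S| .
\]
Where $|u|\le\lambda$, the first term on the right has norm at most $c|S|/400$, by Lemma \ref{lem:convex}(ii).
Where $|u|\ge\lambda$, the element $S$ is a multiple of $\Pi$ and $\ell_+\ge2\lambda$. There $C\to\Pi$ uniformly as
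$\Lambda\to\infty$, and
\[
\Pi\,(D_B\Pi-c\Pi)\,\Pi=\bigl(\la D_B\Pi,\Pi\ra-c\bigr)\Pi=0 .
\]
So (c) holds for all large $\Lambda$. Proposition \ref{prop:gauss}, together with \eqref{eq:MB} and
\eqref{eq:MA}, completes the proof.
\end{proof}

\begin{rem}
Any two admissible choices of $(\lambda,\Lambda,\epsilon)$ for a given knot $u$ lead to isotopic Ricci positive
metrics on $M(u)$. Indeed, we may decrease $\epsilon$ and increase $\Lambda$ freely. Once $\Lambda$ is large enough and
$\epsilon$ is small enough, we may also move $\lambda$ through any given compact interval of admissible values.
\end{rem}

\subsection{Proof of the Main Theorem}
If $2r\ge n$, then $M$ is a homotopy sphere of dimension at least five which bounds a parallelizable
manifold, and the result is Wraith's theorem \cite{Wr}. Suppose that $2r<n$, and take $m=m_j$. Lemma
\ref{lem:seifert} provides a manifold $W$ to which Proposition \ref{prop:desusp} applies. So $M\cong M(u)$
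for some knot $u$, and Theorem \ref{thm:knots} gives the required metric.\qed

\begin{proof}[Proof of Corollary \ref{cor:log}]
(i) We may take $r=\lceil n/2-\log_2n+2\rceil$. For large $n$ we have $2r<n$, and the integer $j=n-2r+1$
satisfies $4\le j\le2\log_2n-3$. By framed surgery \cite{KM}, $M$ bounds an $r$-connected parallelizable
manifold $W$. As before, the cohomology of $W$ vanishes above degree $n-r$. So $W\times D^{j-1}$ has a handle
decomposition with handles of index at most $n-r$; see \cite{Sm2}. Being parallelizable, it immerses in
$\R^{n+j}$. As $n+j=2(n-r)+1$, the immersion can be made injective near the cores of the handles. Hence
$W\times D^{j-1}$ embeds in $S^{n+j}$. Finally
\[
m_j\le n/\sqrt8+O(\log n),\qquad 3r-n\ge n/2-3\log_2n ,
\]
so $3r>n+m_j$ for large $n$. Now apply Proposition \ref{prop:desusp} and Theorem \ref{thm:knots}.

(ii) For $n>126$, every framed $n$-manifold is framed bordant to a homotopy sphere \cite{KM,HHR}. So
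$M\#\Sigma$ bounds a parallelizable manifold for some $\Sigma$, and (i) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:moduli}}
We first recall a model for the spaces involved. Give $\R^{e+1}$ the coordinates $p=(p_0,\dots,p_e)$. Consider
the smooth functions $v$ which equal $p_0$ outside a compact set and have $0$ as a regular value. Let
$\mathcal H_e$ be the component of $p_0$ in the space of such functions. The partitions of $\R^{e+1}$ into
$\{v\le0\}$ and $\{v\ge0\}$ identify $\mathcal H_e$, up to homotopy, with the $h$-cobordism space
$B\mathcal C(D^e)$ for $e\ge5$; see \cite{Wd} and \cite[Section 1.1]{WJR}. The first map in \eqref{eq:conc}
classifies the family of hypersurfaces $v^{-1}(0)$.

The stabilization map $\mathcal H_e\to\mathcal H_{e+1}$ replaces $\{v\le0\}$ by $\{v+t^2\le0\}$, and then straightens
the coordinate $p_0+t^2$. By Igusa's stability theorem \cite{Ig}, it is $k$-connected when
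$e\ge\max(2k+7,3k+4)$. The same is true of the map defined by $v-t^2$, since the two are conjugate under the
involution $v\mapsto-v(-p_0,p_1,\dots,p_e)$.

Now take $m=m_j$ and $e=n-2m\ge3k+7$. The form $Q_j$ is a sum of $m$ positive and $m$ negative squares.
Stabilizing $2m$ times, we can therefore represent any class in $\pi_k\mathcal H_n$ by the hypersurfaces
\begin{equation}\label{eq:stab}
p_0-Q_j(y)+\kappa(y)\,w_b(p)=0\qquad\text{in }\R^{e+1}\times\R^{2m}.
\end{equation}
Here $v_b=p_0+w_b$, $b\in S^k$, is a smooth family in $\mathcal H_e$ with $w_b=0$ at the base point. The function
$\kappa$ has compact support, equals $1$ near $y=0$, and satisfies
\begin{equation}\label{eq:kappa}
|\nabla\kappa(y)|\,|w_b(p)|\le|y|\qquad\text{for all }b,\ p,\ y .
\end{equation}
Such functions $\kappa$ form a convex set, and \eqref{eq:kappa} keeps the equation \eqref{eq:stab} regular. So the
class does not depend on $\kappa$. Replacing $v_b(p)$ by $tv_b(p/t)$, we may make $w_b$ and its support as small
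as we please.

Since $n>2m+6$, the inequality $3r>n+m$ survives if we replace $r$ by $\min(r,\lfloor(n-1)/2\rfloor)$. By Lemma
\ref{lem:seifert} and Proposition \ref{prop:desusp}, we may then assume that $M=M(u)$ with $u^{-1}(0)\ne\emptyset$.
Let $g_0$ be the metric on $M(u)$ given by Theorem \ref{thm:knots}. Near a zero of $u$, choose coordinates
$(p,z)\in\R^{e+1}\times\R^{j-1}$ on $S^d$ in which $u=(z,p_0)$.

Fix a small $\tau>0$. Let $\beta(z)$ be a cut-off function with values in $[0,1]$, equal to $1$ near $0$ and supported
in $\{|z|<\tau/4\}$. Arrange that $|p|$ and $|w_b|$ are less than $\tau/4$ on the support of $w_b$. Then
\[
u_b=\bigl(z,\ p_0+\beta(z)w_b(p)\bigr),
\]
extended by $u$ outside the chart, is a family of knots. By Theorem \ref{thm:knots}, the bundle with fibres
$M(u_b)$ has a fibrewise Ricci positive metric. It remains to identify this bundle.

The fibre $M(u_b)$ is defined in $S^{d+2m}$ by the equation
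\[
Q(y)=\hat u(x)+\chi(|x|)\,(u_b-u)(x/|x|).
\]
Let $\chi_1$ be a function of $|y|^2=1-|x|^2$, with values in $[0,1]$, which equals $1$ for $|y|^2\le\tau$ and vanishes
for $|y|^2\ge2\tau$. Deform the factor $\chi$ in the last term linearly to $\chi_1$. This changes the equation only at
points where $|y|^2>\tau$ and $x/|x|$ lies in the support of $u_b-u$. At a solution of this kind we have
$|Q(y)|<\tau<|y|^2$, so $Q$ is a submersion along the sphere through $y$. The equation thus stays regular, and the
bundle does not change.

After the deformation, the fibres agree with $M$ outside a small neighbourhood of the point $p=0$, $z=0$, $y=0$.
In the coordinates $(p,z,y)$ on this neighbourhood, the first $j-1$ equations say that
$z=(Q_1(y),\dots,Q_{j-1}(y))$. Eliminating $z$ turns the last equation into \eqref{eq:stab}, with
\[
\kappa(y)=\chi_1(|y|^2)\,\beta\bigl(Q_1(y),\dots,Q_{j-1}(y)\bigr).
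\]
This function does not depend on $w_b$, so \eqref{eq:kappa} holds once $w_b$ is small enough. Our bundle is therefore
obtained from $S^k\times M$ by replacing a disc in each fibre with the hypersurface \eqref{eq:stab}. In other words,
it is the image of the given class under \eqref{eq:conc}. Over the base point $u_b=u$, and by the Remark above the
metric on that fibre is isotopic to $g_0$. Hence the class lifts to $\pi_k(\M^{\Ric>0}_{x_0}(M),[g_0])$.\qed

\begin{thebibliography}{BHSW}

\bibitem[AD]{AD} W.~N.~Anderson and R.~J.~Duffin, \emph{Series and parallel addition of matrices},
J. Math. Anal. Appl. 26 (1969), 576--594.

\bibitem[BHSW]{BHSW} B.~Botvinnik, B.~Hanke, T.~Schick and M.~Walsh, \emph{Homotopy groups of the moduli
space of metrics of positive scalar curvature}, Geom. Topol. 14 (2010), 2047--2076.

\bibitem[BWW]{BWW} B.~Botvinnik, M.~G.~Walsh and D.~J.~Wraith, \emph{Homotopy groups of the observer moduli
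space of Ricci positive metrics}, Geom. Topol. 23 (2019), 3003--3040; arXiv:1712.05937.

\bibitem[BG]{BG} C.~P.~Boyer and K.~Galicki, \emph{Highly connected manifolds with positive Ricci curvature},
Geom. Topol. 10 (2006), 2219--2235.

\bibitem[BGN]{BGN} C.~P.~Boyer, K.~Galicki and M.~Nakamaye, \emph{Sasakian geometry, homotopy spheres and
positive Ricci curvature}, Topology 42 (2003), 981--1002.

\bibitem[Br]{Br} G.~E.~Bredon, \emph{Regular $O(n)$-manifolds, suspension of knots, and knot periodicity},
Bull. Amer. Math. Soc. 79 (1973), 87--91.

\bibitem[CW]{CW} D.~Crowley and D.~J.~Wraith, \emph{Positive Ricci curvature on highly connected manifolds},
J. Differential Geom. 106 (2017), 187--243.

\bibitem[Fa]{Fa} M.~Farber, \emph{Isotopy types of knots of codimension two}, Trans. Amer. Math. Soc. 261
(1980), 185--209.

\bibitem[FKM]{FKM} D.~Ferus, H.~Karcher and H.~F.~M\"unzner, \emph{Cliffordalgebren und neue isoparametrische
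Hyperfl\"achen}, Math. Z. 177 (1981), 479--502.

\bibitem[GL]{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive
scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[HHR]{HHR} M.~A.~Hill, M.~J.~Hopkins and D.~C.~Ravenel, \emph{On the nonexistence of elements of Kervaire
invariant one}, Ann. of Math. 184 (2016), 1--262.

\bibitem[Hi]{Hi} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974), 1--55.

\bibitem[Ig]{Ig} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988), 1--355.

\bibitem[Ja]{Ja} K.~J\"anich, \emph{Differenzierbare Mannigfaltigkeiten mit Rand als Orbitr\"aume differenzierbarer
$G$-Mannigfaltigkeiten ohne Rand}, Topology 5 (1966), 301--320.

\bibitem[KN]{KN} L.~H.~Kauffman and W.~D.~Neumann, \emph{Products of knots, branched fibrations and sums of
singularities}, Topology 16 (1977), 369--393.

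\bibitem[KM]{KM} M.~A.~Kervaire and J.~W.~Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963),
504--537.

\bibitem[Le]{Le} J.~Levine, \emph{A classification of differentiable knots}, Ann. of Math. 82 (1965), 15--50.

\bibitem[Na]{Na} J.~C.~Nash, \emph{Positive Ricci curvature on fibre bundles}, J. Differential Geom. 14 (1979),
241--254.

\bibitem[PW]{PW} J.~Pan and G.~Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension},
Geom. Funct. Anal. 32 (2022), 676--685.

\bibitem[Re]{Re} P.~Reiser, \emph{Positive Ricci curvature on connected sums of fibre bundles}, arXiv:2406.02274.

\bibitem[RW]{RW} P.~Reiser and D.~J.~Wraith, \emph{A generalization of the Perelman gluing theorem and
applications}, arXiv:2308.06996.

\bibitem[SY]{SY} J.-P.~Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$},
J. Differential Geom. 33 (1991), 127--137.

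\bibitem[Sm1]{Sm1} S.~Smale, \emph{A Vietoris mapping theorem for homotopy}, Proc. Amer. Math. Soc. 8 (1957),
604--610.

\bibitem[Sm2]{Sm2} S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962), 387--399.

\bibitem[St]{St} S.~Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992),
511--540.

\bibitem[Wd]{Wd} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, Current trends in
algebraic topology, Part 1, CMS Conf. Proc. 2 (1982), 141--184.

\bibitem[WJR]{WJR} F.~Waldhausen, B.~Jahren and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple
maps}, Ann. of Math. Studies 186, Princeton University Press, 2013.

\bibitem[Wa]{Wa} C.~T.~C.~Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology 5
(1966), 73--94.

\bibitem[Wr]{Wr} D.~J.~Wraith, \emph{Exotic spheres with positive Ricci curvature}, J. Differential Geom. 45 (1997),
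638--649.

\end{thebibliography}
\end{document}
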